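\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bL}{\overline{\Lambda}}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Universal quadratic forms of bounded rank]{Finiteness of Totally Real Fields with a Universal Quadratic Form of Bounded Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of B.~M.~Kim provides infinitely many real quadratic fields with a universal quadratic form in eight variables. We prove that no such family exists in the absence of quadratic subfields: for all $d$ and $r$, only finitely many totally real fields of degree $d$ without a quadratic subfield admit a universal quadratic lattice of rank $r$. In particular, in every odd degree the minimal rank of a universal lattice tends to infinity with the discriminant. The same holds for the number of indecomposable integers modulo totally positive units. The proof combines a volume comparison with a study of limits of rings of integers in the space of lattices.
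\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a totally real number field. A totally positive definite quadratic $\cO_K$-lattice is \emph{universal} if it represents every totally positive integer of $K$. The sum of four squares is universal over $\bQ$, and the sum of three squares over $\bQ(\sqrt5)$ \cite{Maa41}. Siegel \cite{Sie45} showed that no sum of squares is universal over any other totally real field. Universal lattices nevertheless always exist, as a consequence of \cite{HKK78}. We write $R(K)$ for their smallest rank. A central problem is to describe the fields for which $R(K)$ is small; see \cite{Kal23b} for a survey.

Kitaoka conjectured that $R(K)=3$ for only finitely many $K$. Kala and Yatsyna \cite{KY23} proved this finiteness in each fixed degree. Among real quadratic fields, only finitely many have $R(K)\le7$ \cite{KKP22}. In rank $8$ finiteness fails: B.~M.~Kim \cite{Kim00} constructed a universal octonary form over $\bQ(\sqrt{n^2-1})$ whenever $n^2-1$ is squarefree.

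For arbitrary rank, the results in the literature concern special families or hold outside a set of density zero. Blomer and Kala \cite{BK15,Kal16} showed that $R(K)$ is unbounded on real quadratic fields. Unboundedness was extended to cubic fields \cite{Yat19,KT23}, to multiquadratic fields \cite{KS19}, and to every degree divisible by $2$ or $3$ \cite{Kal23a}. The fields with $R(K)\le r$ have density zero among quadratic fields \cite{KYZ} and among multiquadratic fields of a given degree \cite{Man24}. These results leave the following question.

\begin{question}
Does Kim's phenomenon occur in degree $d\ge3$? That is, can $R(K)$ remain bounded on an infinite set of totally real fields of degree $d$?
\end{question}

In this paper we show that the answer is negative for every odd $d$. In even degree, it is negative for fields without a quadratic subfield.

\section{Main results}

\subsection{Finiteness of fields with a universal lattice of bounded rank}

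Our lattices need not be free or classical. We only require the quadratic form to take values in $\cO_K$.

\begin{thm}\label{thm:main}
Let $d$ and $r$ be positive integers. Only finitely many totally real fields of degree $d$ without a quadratic subfield admit a universal lattice of rank at most $r$.
\end{thm}

The theorem covers all fields of odd degree. It also covers all primitive fields of degree $d\ge3$, for instance those whose Galois closure has group $S_d$. By Kim's examples, the hypothesis on subfields cannot be dropped. Theorem~\ref{thm:main} is a consequence of the following more precise statement.

\begin{thm}\label{thm:structure}
Let $d$, $r$ and $m$ be positive integers, and let $\mathcal K$ be an infinite set of totally real fields of degree $d$. Suppose that every $K\in\mathcal K$ admits a totally positive definite lattice of rank at most $r$ which represents $m\alpha$ for every totally positive $\alpha\in\cO_K$. Then one of the following holds.
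\begin{enumerate}
\item Infinitely many quadratic fields are contained in members of $\mathcal K$.
\item There is a real quadratic field $F$ such that infinitely many quadratic extensions of $F$ are contained in members of $\mathcal K$.
\end{enumerate}
\end{thm}

We outline the proof. Comparing the volumes of two balls, we first show that a universal lattice of bounded rank forces every nonzero $y\in\cO_K$ to dominate a totally positive integer, up to a constant, at all real places (Proposition~\ref{prop:domination}). We then take a sequence of fields $K$ whose proper subfields all lie in a fixed field $F$. The domination property implies that the successive minima of $\cO_K/\cO_F$ are all comparable (Proposition~\ref{prop:shape}). After rescaling the real places, $\cO_K$ therefore converges to a lattice, and a part of the universal form becomes independent of $K$. As a result, the coordinate axes of the limit lattice are algebraic (Proposition~\ref{prop:axis}). The Galois conjugates of an axis span a subfield of $K$, which leaves only two cases: $[K:F]=2$, or $K$ is cubic. Separate arguments exclude the cubic case and show that $[F:\bQ]\le2$.

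\begin{rmk}
We comment on the scope of the results and on earlier methods.
\begin{enumerate}
\item The proof is by compactness and gives no explicit bound for the discriminant. The degree is fixed throughout, so we make no claim about Kitaoka's conjecture across all degrees. We also do not decide whether infinite families of bounded rank exist in even degrees $d\ge4$.
\item The idea of regarding a universal lattice as a $\bZ$-lattice and bounding its number of short vectors comes from \cite{Yat19,KT23,KYZ}, where the norm is a trace form attached to an element of the codifferent. We use instead a box that is maximal for the lattice itself.
\item The use of units in Subsection~\ref{subsec:relative} follows the idea of the isolation theorem of Cassels and Swinnerton-Dyer \cite{CSD55}.
\end{enumerate}
\end{rmk}

\subsection{Indecomposable integers}

A totally positive integer is \emph{indecomposable} if it is not a sum of two totally positive integers. Let $\iota(K)$ be the number of indecomposables modulo totally positive units.

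\begin{thm}[Corollary~\ref{cor:indec}]
For all $d$ and $N$, only finitely many totally real fields of degree $d$ without a quadratic subfield satisfy $\iota(K)\le N$.
\end{thm}

\subsection{Organization of the paper}

Section~\ref{sec:maps} establishes the domination property and its consequences for limit lattices. Section~\ref{sec:shape} determines the shape of the ring of integers along a minimal sequence of fields. Theorems~\ref{thm:main} and~\ref{thm:structure} are proved in Section~\ref{sec:proof}. Section~\ref{sec:app} contains the application to indecomposables.

\section*{Notation and conventions}

For a totally real field $K$, we let $\Sigma$ be its set of real embeddings and identify $K_\bR=K\otimes\bR$ with $\bR^\Sigma$. We write $z_\sigma$ for the coordinates of $z\in K_\bR$ and put $\|z\|=\max_\sigma|z_\sigma|$. The set of totally positive integers is $\cO_K^+$.

We work with sequences of fields $K=K_n$ of fixed degree, index their embeddings by a fixed set $\Sigma$, and usually omit $n$. The symbols $O$, $o$, $\ll$ and $\asymp$ refer to $n\to\infty$, and assertions are meant for all large $n$. We pass to subsequences freely. In particular, bounded integer data may be assumed constant.

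Besides Minkowski's two theorems, we use the following fact from reduction theory \cite{Cas59}. A lattice in a normed space has a \emph{reduced basis} $b_1,\dots,b_s$, meaning that
\[
\Bigl\|\sum t_ib_i\Bigr\|\ge c\max_i|t_i|\,\|b_i\|\qquad(t_i\in\bR),
\]
where $c>0$ depends only on $s$.

\section{Positive quadratic maps and their limits}\label{sec:maps}

\subsection{The domination property}

We will use only the $\bZ$-module structure of a universal lattice. For free $\bZ$-modules $W$ and $\Lambda$ of finite rank, a \emph{quadratic map} $q\colon W\to\Lambda$ is a map of the form $q(v)=B(v,v)$, with $B\colon W_\bQ\times W_\bQ\to\Lambda_\bQ$ symmetric and bilinear. We extend $q$ and $B$ to $W_\bR$.

\begin{defn}
A totally real field $K$ has \emph{property $\mathrm U(\rho,m)$} if there is a quadratic map $q\colon W\to\cO_K$, with $W$ of rank at most $\rho$, such that $q(v)$ is totally positive for all nonzero $v\in W$ and $q(W)\supset m\cO_K^+$.
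\end{defn}

For such a map, each form $q(v)_\sigma$ is positive semidefinite on $W_\bR$. The form $\Tr q$ is positive definite, since it is rational and positive on nonzero rational vectors. The fields in Theorem~\ref{thm:structure} have property $\mathrm U(rd,m)$.

\begin{lemma}\label{lem:descent}
If $K$ has property $\mathrm U(\rho,m)$, then a subfield $E$ has property $\mathrm U(\rho,m[K:E])$.
\end{lemma}

\begin{proof}
Use the map $\Tr_{K/E}\circ q$.
\end{proof}

\begin{prop}\label{prop:domination}
Let $K$ have degree $d\ge2$ and property $\mathrm U(\rho,m)$, with quadratic map $q$. There is a constant $C=C(d,\rho,m)$ such that, for every nonzero $y\in\cO_K$, some nonzero $v\in W$ satisfies
\[
0<q(v)_\sigma\le C|y_\sigma|\qquad\text{for all }\sigma\in\Sigma.
\]
\end{prop}

\begin{proof}
Let $C$ be an integer larger than $(1+2\sqrt{m(d+1)})^\rho$. Call $T\in\bR_{>0}^\Sigma$ \emph{empty} if no nonzero $v\in W$ has $q(v)_\sigma<T_\sigma$ for all $\sigma$. Suppose that $T=(C|y_\sigma|)_\sigma$ is empty.

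For each $\sigma$ in turn, replace $T_\sigma$ by
\[
\min\{q(v)_\sigma\mid v\in W\smallsetminus\{0\},\ q(v)_{\sigma'}<T_{\sigma'}\text{ for all }\sigma'\ne\sigma\}.
\]
The set is nonempty: Minkowski's theorem gives a nonzero $x\in\cO_K$ that is arbitrarily small at all $\sigma'\neq\sigma$, and $mx^2$ is represented. The minimum is attained because $\Tr q$ is positive definite. Each step keeps $T$ empty and does not decrease it.

At the end we have an empty $T$ with $T_\sigma\ge C|y_\sigma|$. For every $\sigma$ we also have a vector $v^{\sigma}$ such that $q(v^\sigma)_\sigma=T_\sigma$ and $q(v^\sigma)_{\sigma'}\le T_{\sigma'}$ for all $\sigma'$. Hence $\beta=\sum_\sigma q(v^\sigma)$ satisfies $T_\sigma\le\beta_\sigma\le dT_\sigma$.

The $C$ integers $\beta+iy$, for $0\le i<C$, are therefore totally positive and at most $(d+1)T_\sigma$ at every $\sigma$. Their multiples by $m$ are represented by $C$ distinct vectors. For the norm $\max_\sigma(q(v)_\sigma/T_\sigma)^{1/2}$ on $W_\bR$, these vectors lie in the ball of radius $\sqrt{m(d+1)}$. Their mutual distances are at least $1$, because $T$ is empty. Comparing volumes gives $C\le(1+2\sqrt{m(d+1)})^\rho$, a contradiction.
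\end{proof}

\subsection{Passing to the limit}

\begin{defn}
Let $\Lambda$ be a free $\bZ$-module of finite rank, and let $(\ell_\sigma)_{\sigma\in I}$ be a basis of the dual of $\Lambda_\bR$. A quadratic map $q\colon W\to\Lambda$ is \emph{dominating} if every $\ell_\sigma\circ q$ is positive semidefinite and there is a constant $C$ with the following property: for every nonzero $y\in\Lambda$, some $v\in W$ satisfies
\[
q(v)\ne0,\qquad \ell_\sigma(q(v))\le C|\ell_\sigma(y)|\quad(\sigma\in I).
\]
The \emph{$\sigma$-axis} is the line in $\Lambda_\bR$ on which all $\ell_{\sigma'}$ with $\sigma'\ne\sigma$ vanish.
\end{defn}

\begin{lemma}\label{lem:limit}
Let $K=K_n$ be fields of degree $d\geq2$ with property $\mathrm U(\rho,m)$. Suppose that we are given identifications of $\bZ$-modules $\cO_{K_n}=\Lambda$ and numbers $T_{\sigma,n}>0$ such that the linear forms $z\mapsto z_\sigma/T_{\sigma,n}$ on $\Lambda$ converge to linearly independent forms $\ell_\sigma$. Then, after passing to a subsequence, there is a dominating map $q_0\colon W_0\to\Lambda$, independent of $n$, such that
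\begin{equation}\label{eq:exact}
q_0(v)_\sigma\ge0\quad\text{in }K_n\otimes\bR\qquad\text{for all }v\in W_{0,\bR},\ \sigma\in\Sigma\text{ and }n.
\end{equation}
\end{lemma}

\begin{proof}
Let $q_n\colon W_n\to\cO_{K_n}$ be the given maps, and equip $W_n$ with the Euclidean norm
\[
|v|^2=\sum_\sigma q_n(v)_\sigma/T_{\sigma,n}.
\]
Choose reduced bases. We may assume that the first $\rho_0$ basis vectors have bounded norm and that the norms of the others tend to infinity. Identify the span of the first $\rho_0$ vectors with a fixed module $W_0$.

By the Cauchy--Schwarz inequality for the forms $q_n(v)_\sigma$, the coefficients of $q_n|_{W_0}$ are bounded elements of $\Lambda$. So we may assume that $q_n|_{W_0}=q_0$ is constant. This gives \eqref{eq:exact}, and in the limit $\ell_\sigma\circ q_0$ is positive semidefinite.

Fix a nonzero $y\in\Lambda$. The vectors $v_n$ provided by Proposition~\ref{prop:domination} have bounded norm. Nonzero vectors of $W_n$ have norm bounded away from zero, since their images are nonzero elements of $\Lambda$ with nonnegative coordinates. Hence $v_n$ lies in a fixed finite subset of $W_0$. Any value taken infinitely often satisfies the required inequalities for $y$.
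\end{proof}

\subsection{The axes of a limit lattice}

\begin{prop}\label{prop:axis}
Suppose that $|I|\ge2$ and that $q\colon W\to\Lambda$ is dominating. Fix $\sigma_1\in I$. Let $U\subset\Lambda_\bQ$ be the smallest subspace such that $U_\bR$ contains the $\sigma_1$-axis, and put $j=\dim U$. Then $U_\bR$ has a basis $u_1,\dots,u_j$ with the following properties.
\begin{enumerate}
\item The vector $u_1$ spans the axis. Its coordinates generate a number field of degree $j$, which is the field of definition of the axis, and $u_1,\dots,u_j$ are its Galois conjugates.
\item Each $u_i$ belongs to $q(W_\bR)$.
\item For $\sigma\ne\sigma_1$, the form $\ell_\sigma$ is nonzero on at most one of the $u_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a rational linear form $\varphi$ on $\Lambda_\bQ$ which is a combination of the $\ell_\sigma$ with positive coefficients, and put $G=\varphi\circ B$. The radical of $G$ is rational and is contained in the radical of $B$. Dividing by it, we may assume that $G$ is positive definite. Let $u_1$ be the point of the axis with $\varphi(u_1)=1$. Put
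\[
|z|_*=\sum_{\sigma\ne\sigma_1}|\ell_\sigma(z)|,\qquad P(v)=|q(v)|_*.
\]
Thus $P$ is a positive semidefinite quadratic form.

\emph{Algebraicity.} By Minkowski's theorem and domination, $P$ takes arbitrarily small values on $W\smallsetminus\{0\}$. So its radical $N_1\subset W_\bR$ is nonzero. We have
\[
N_1=\{v\mid B(v,w)=G(v,w)u_1\text{ for all }w\in W_\bR\}.
\]
For a rational linear form $\psi$ on $\Lambda_\bQ$, define a rational $G$-self-adjoint operator $A_\psi$ by $\psi(B(v,w))=G(A_\psi v,w)$. Then $N_1$ is the joint eigenspace of the $A_\psi$ with eigenvalues $\psi(u_1)$. Consequently $u_1$ is algebraic, and its distinct conjugates $u_1,\dots,u_h$ are real. They correspond to nonzero, mutually orthogonal joint eigenspaces $N_1,\dots,N_h$. A unit vector of $N_i$ is mapped by $q$ to $u_i$, which proves (2). The $u_i$ span $U_\bR$, so $j\le h$. Since $\varphi$ is rational, the coordinates of $u_1$ generate the field of definition of the axis.

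\emph{Values near the axis.} The sum $\bigoplus N_i$ and its orthogonal complement $W'$ are defined over $\bQ$. Writing $v=\sum v_i+w$ with $v_i\in N_i$ and $w\in W'$, we obtain
\[
q(v)=\sum_{i=1}^hG(v_i,v_i)u_i+q(w),\qquad P(v)=\sum_{i=2}^hG(v_i,v_i)|u_i|_*+P(w).
\]
Here $|u_i|_*>0$ for $i\ge2$, and $P$ is positive definite on $W'$. The projection of $W$ to $W'$ is a lattice, so $w=0$ when $v\in W$ and $P(v)$ is small. If in addition $v\ne0$, the numbers $G(v_i,v_i)$ are the conjugates of a nonzero algebraic number with bounded denominator. Their product is therefore bounded below. We conclude that there are $\varepsilon_0,c>0$ such that every nonzero $\alpha\in q(W)$ with $|\alpha|_*<\varepsilon_0$ satisfies
\begin{equation}\label{eq:liouville}
\alpha\in\sum_{i=1}^h\bR_{\ge0}u_i,\qquad \ell_{\sigma_1}(\alpha)\,|\alpha|_*^{h-1}\ge c.
\end{equation}

If $j=1$, then $u_1$ is rational and the proof is complete. Suppose that $j\ge2$. Minkowski's theorem in $U$ gives, for small $\varepsilon$, a nonzero $y\in U\cap\Lambda$ with $|y|_*\le\varepsilon$ and $|\ell_{\sigma_1}(y)|\ll\varepsilon^{1-j}$. Domination and \eqref{eq:liouville} give $\varepsilon^{h-j}\gg1$. Hence $h=j$, which proves (1).

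\emph{Proof of} (3). The forms $\ell_\sigma$ with $\sigma\ne\sigma_1$ span the dual of $U_\bR/\bR u_1$. Choose a basis $\ell_{\sigma_2},\dots,\ell_{\sigma_j}$ among them, and fix $i\ge2$ and a small $\varepsilon_1>0$. For $t\to0$, Minkowski's theorem gives a nonzero $y\in U\cap\Lambda$ with
\[
|\ell_{\sigma_i}(y)|\le\varepsilon_1,\qquad|\ell_{\sigma_{i'}}(y)|\le t\quad(i'\ne1,i),\qquad|\ell_{\sigma_1}(y)|\ll t^{2-j}.
\]
The element $\alpha\in q(W)$ dominated by $y$ satisfies \eqref{eq:liouville}. Therefore $|\alpha|_*\gg t^{(j-2)/(j-1)}$, whereas $\ell_{\sigma_{i'}}(\alpha)\ll t$ for $i'\ne1,i$. A limit of $\alpha/|\alpha|_*$ modulo $\bR u_1$ is then a nonzero nonnegative combination of $u_2,\dots,u_j$ which is annihilated by all these $\ell_{\sigma_{i'}}$.

The matrix $(\ell_{\sigma_i}(u_{i'}))_{i,i'\ge2}$ has nonnegative entries by (2), and we have just shown that its inverse has nonnegative entries too. Hence it is a monomial matrix. Every $\ell_\sigma$ with $\sigma\ne\sigma_1$ that is nonzero on $U_\bR$ belongs to some such basis, and (3) follows.
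\end{proof}

\section{The shape of the ring of integers}\label{sec:shape}

\subsection{Minimal sequences}\label{subsec:minimal}

A \emph{minimal sequence} is a sequence of totally real fields $K=K_n$ of a fixed degree $d$ such that
\begin{itemize}
\item all $K_n$ have property $\mathrm U(\rho,m)$ for fixed $\rho$ and $m$;
\item their discriminants tend to infinity;
\item there is a fixed field $F\subsetneq K_n$ containing every proper subfield of $K_n$.
\end{itemize}
Put $f=[F:\bQ]$. For a place $\tau$ of $F$, let $\Sigma_\tau\subset\Sigma$ be the set of places above $\tau$. We may assume that this partition is independent of $n$.

Let $X=X_n$ be the length of a shortest nonzero vector of the lattice $\cO_K/\cO_F$ in $K_\bR/F_\bR$, with the quotient norm. Such a vector has a representative $x$ with $\|x\|\ll X+1$, and $x$ generates $K$. Hence $X\to\infty$.

\subsection{Comparison of the successive minima}

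\begin{prop}\label{prop:shape}
After passing to a subsequence of a minimal sequence, $\cO_K/\cO_F$ has a reduced basis all of whose vectors have length $\asymp X$.
\end{prop}

\begin{proof}
Choose a reduced basis. We may assume that the length of each basis vector is either $O(X)$ or grows faster than $X$. Let $M\subset\cO_K$ be the preimage of the span of the vectors of the first kind, and put $V=M\otimes\bQ$. An integer at distance $O(X)$ from $V_\bR$ belongs to $M$. In particular, $M$ is an $\cO_F$-module. We will show that $V$ is a field. Since $V\supsetneq F$, this gives $V=K$, as required.

The action of $\cO_F$ on $M/\cO_F$ has bounded matrices, which we may take to be constant. So there are $x_1,\dots,x_k\in M$ with $\|x_i\|=O(X)$ such that every $z\in M$ is uniquely of the form
\[
z=a_0+a_1x_1+\dots+a_kx_k,\qquad a_i\in N^{-1}\cO_F,
\]
with $N$ fixed. Write $a=(a_1,\dots,a_k)$ and $P_\sigma=((x_1)_\sigma,\dots,(x_k)_\sigma)\in\bR^k$. Then
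\[
z_\sigma=\tau(a_0)+\tau(a)\cdot P_\sigma\qquad(\sigma\in\Sigma_\tau).
\]
We may assume that $P_\sigma/X$ converges to a point $p_\sigma$. Since the basis is reduced, for each $\tau$ the points $p_\sigma$ with $\sigma\in\Sigma_\tau$ affinely span $\bR^k$.

\emph{Step 1: a test element.} Fix $\tau$ and $\sigma_1,\dots,\sigma_k\in\Sigma_\tau$ such that the $p_{\sigma_i}$ affinely span a hyperplane $H$. Let $\nu$ be a unit normal to $H$. We claim that for each small $\varepsilon>0$ and large $n$ there is a totally positive $\alpha\in M$, with coefficient vector $a$, such that
\begin{equation}\label{eq:test}
\alpha_{\sigma_1}=O(\varepsilon),\qquad\tau(a)=t\nu+O(\varepsilon),\qquad c\le|t|\le C_\varepsilon.
\end{equation}
Here $c>0$ and the constants in $O(\varepsilon)$ are independent of $\varepsilon$ and $n$.

Choose one place above each place of $F$, taking $\sigma_1$ above $\tau$, and call this set $S$. On $\cO_F+\sum\cO_Fx_i$, consider the linear forms $z_\sigma$ for $\sigma\in S$, together with the coordinates of all the vectors $\tau'(a)$. Their determinant is independent of $n$. By Minkowski's theorem there is a nonzero $y$ for which the following are at most $\varepsilon$ in size: the numbers $y_\sigma$ for $\sigma\in S$, the vectors $\tau'(a)$ for $\tau'\ne\tau$, and the component of $\tau(a)$ orthogonal to $\nu$. The remaining component is bounded in terms of $\varepsilon$.

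It follows that $\|y\|=O_\varepsilon(X)$, and that $y_\sigma=O(\varepsilon X)$ both for $\sigma\notin\Sigma_\tau$ and for $\sigma=\sigma_1,\dots,\sigma_k$. Proposition~\ref{prop:domination} gives a totally positive $\alpha$ with the same bounds and with $\alpha_\sigma=O(\varepsilon)$ on $S$. Then $\alpha\in M$, and its coefficients satisfy $\tau'(a)=O(\varepsilon)$ for $\tau'\ne\tau$ and $\tau(a)=t\nu+O(\varepsilon)$, with $|t|\le C_\varepsilon$. If $t$ and $\varepsilon$ were both small, we would have $a=0$. Then $\alpha$ would be a nonzero integer of $F$ with all conjugates $O(\varepsilon)$, which is impossible. This proves \eqref{eq:test}.

\emph{Step 2: the points $p_\sigma$ above $\tau$ are the vertices of a simplex.} For $\sigma\in\Sigma_\tau$ we have
\begin{equation}\label{eq:positive}
0<\alpha_\sigma=\alpha_{\sigma_1}+\tau(a)\cdot(P_\sigma-P_{\sigma_1}).
\end{equation}
Divide by $X$, let $n\to\infty$, and take $\varepsilon$ small. We find that all the $p_\sigma$ lie on one side of $H$, and that $t\nu$ points to that side. Thus every hyperplane spanned by these points is a supporting hyperplane.

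If there were more than $k+1$ distinct points, some $k+2$ of them would satisfy a unique affine relation, up to scaling. Two of its coefficients would have the same sign. The hyperplane through the other $k$ points would then strictly separate the two corresponding points, a contradiction.

\emph{Step 3: if $\sigma,\sigma'\in\Sigma_\tau$ and $p_\sigma=p_{\sigma'}$, then $P_\sigma-P_{\sigma'}\to0$.} Otherwise we may assume that $|P_{\sigma'}-P_\sigma|$ is bounded below and that the direction of $P_{\sigma'}-P_\sigma$ converges to a unit vector $w$. Apply \eqref{eq:test} with $\sigma_1=\sigma$ to a facet through $p_\sigma$ with inner normal $\nu$. By \eqref{eq:positive} at $\sigma'$, letting $\varepsilon\to0$, we get $\nu\cdot w\ge0$. Interchanging $\sigma$ and $\sigma'$ gives $\nu\cdot w\le0$. The normals of the $k$ facets through $p_\sigma$ span $\bR^k$, so $w=0$, which is absurd.

\emph{Step 4: $V$ is a field.} For each $\tau$, choose one point $P_\sigma$ over each vertex of the simplex. Interpolate the product of the $i$-th and $i'$-th coordinates at these $k+1$ points by an affine function. Its gradient is $O(X)$. By Step~3, it agrees with that product up to $o(X)$ at every $P_\sigma$ with $\sigma\in\Sigma_\tau$. Hence $x_ix_{i'}$ is at distance $o(X)$ from $V_\bR$, and so it lies in $M$.
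\end{proof}

\subsection{The limit lattices}\label{subsec:models}

Using the basis of Proposition~\ref{prop:shape}, identify $\cO_K/\cO_F$ with a fixed module $\bL$. We may assume that $\cO_F$ acts on $\bL$ by fixed matrices and that $z\mapsto z/X$ converges to an $F$-linear isomorphism
\[
\pi\colon\bL_\bR\longrightarrow\bR^\Sigma/F_\bR.
\]

A \emph{section} is a set $S\subset\Sigma$ containing exactly one place $S(\tau)$ above each $\tau$. Given $S$, lift the basis of $\bL$ to integers that are bounded at the places in $S$, and add a fixed basis of $\cO_F$. This identifies $\cO_K$ with a fixed $\cO_F$-module $\Lambda_S\supset\cO_F$. We may assume that the limits
\[
\ell_\sigma(z)=\lim z_\sigma\quad(\sigma\in S),\qquad\ell_\sigma(z)=\lim z_\sigma/X\quad(\sigma\notin S)
\]
exist. For $\sigma\in\Sigma_\tau\smallsetminus S$, the form $\ell_\sigma$ factors through $\bL$, where it equals $\pi(z)_\sigma-\pi(z)_{S(\tau)}$. The forms $\ell_\sigma$ are therefore linearly independent. Lemma~\ref{lem:limit} provides a dominating map $q_S\colon W_S\to\Lambda_S$ satisfying \eqref{eq:exact}. We do this for all sections.

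\begin{lemma}\label{lem:quotient}
The induced map $\bar q_S\colon W_S\to\bL$ is dominating for the forms $(\ell_\sigma)_{\sigma\notin S}$.
\end{lemma}

\begin{proof}
Let $\bar y\in\bL$ be nonzero, and let $C$ be the constant for $q_S$. By Dirichlet's theorem on the torus $F_\bR/\cO_F$, a bounded positive multiple of $\bar y$ has a lift $y$ with $|\ell_\sigma(y)|<1/C$ for all $\sigma\in S$. The nonzero element $q_S(v)$ dominated by $y$ has $0\le\ell_\sigma(q_S(v))<1$ for all $\sigma\in S$. So it does not belong to $\cO_F$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

In the first three subsections we fix a minimal sequence and keep the notation of Subsection~\ref{subsec:models}.

\subsection{The subfield attached to an axis}

\begin{prop}\label{prop:dichotomy}
Suppose that $[K:F]\ge3$. Then $F=\bQ$ and $d=3$. Moreover, for each $\sigma_1\in\Sigma$, the line in $\bL_\bR$ that $\pi$ sends to the class of the $\sigma_1$-th coordinate line has a quadratic field of definition.
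\end{prop}

\begin{proof}
Fix $\sigma_1$, lying above $\tau_1$, and put $\Sigma'_\tau=\Sigma_\tau\smallsetminus\{\sigma_1\}$. For every section $S$ avoiding $\sigma_1$, the line in the statement is the $\sigma_1$-axis of $\bL$. Apply Proposition~\ref{prop:axis} to $\bar q_S$. The space $U\subset\bL_\bQ$ and the conjugate lines $\bR u_1,\dots,\bR u_j$ do not depend on $S$. We fix one choice of the vectors $u_i$.

The vector $u_1$ is an eigenvector of $F$ with character $\tau_1$. So each $u_i$ is an eigenvector of $F$ with some character $\tau$, and we then say that $u_i$ lies over $\tau$. By Galois conjugation, the same number $e\ge1$ of the $u_i$ lies over each $\tau$. In particular $U$ is an $F$-subspace of dimension $e$ over $F$. Let $\widetilde U\subset K$ be its preimage. If $u_i$ lies over $\tau$, then it has a representative $\hat u_i\in\widetilde U_\bR\subset K_\bR$ supported on $\Sigma_\tau$, with $\|\hat u_i\|=O(X)$. We normalize $\hat u_1$ to vanish at one place of $\Sigma'_{\tau_1}$.

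\emph{Step 1: at most one $u_i$ with $i\ge2$ lies over each $\tau$.} Such a $u_i$ defines a function $\pi(u_i)$ on $\Sigma'_\tau$, up to an additive constant. This function is nonconstant, because $u_i$ is not a multiple of $u_1$. By Proposition~\ref{prop:axis}(3), applied with all choices of $S(\tau)$, two places of $\Sigma'_\tau$ are distinguished by at most one of these functions.

Suppose that both $u_i$ and $u_{i'}$ lie over $\tau$, with $i,i'\geq2$ distinct, and fix $\sigma\in\Sigma'_\tau$. Choose $\sigma'$ distinguished from $\sigma$ by $u_i$, and $\sigma''$ distinguished from $\sigma$ by $u_{i'}$. Then both functions distinguish $\sigma'$ from $\sigma''$, a contradiction. Hence
\begin{equation}\label{eq:cases}
e=1,\qquad\text{or}\qquad e=2\text{ and }F=\bQ.
\end{equation}

\emph{Step 2: the values of $\hat u_i$.} Let $u_i$ lie over $\tau$, with $i\ge2$. Take $\sigma\in\Sigma'_\tau$ and a section $S$ containing $\sigma$ and avoiding $\sigma_1$. By Proposition~\ref{prop:axis}(2), a fixed nonzero multiple of $u_i$ lifts to a fixed vector $q_S(v)$. By \eqref{eq:exact}, this lift is nonnegative at every place of $K$, while its value at $\sigma$ is $O(1)$. Thus $(\hat u_i)_\sigma$ is within $O(1)$ of the minimum or the maximum of $\hat u_i$ on $\Sigma_\tau$. It follows that $\Sigma'_\tau$ splits into two blocks, on each of which $\hat u_i$ is constant up to $O(1)$.

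For $\hat u_1$ we have a stronger estimate. Take $\sigma,\sigma'\in\Sigma'_{\tau_1}$ and a section $S$ containing $\sigma$. Apply Proposition~\ref{prop:axis}(2) to $q_S$ itself. It gives a fixed vector $u\in q_S(W_{S,\bR})$ on the $\sigma_1$-axis of $\Lambda_S$, with $\ell_{\sigma_1}(u)>0$. Then $u_\sigma\to\ell_\sigma(u)=0$, and $u_{\sigma'}\ge0$ by \eqref{eq:exact}. The image of $u$ in $\bL_\bR$ is a fixed positive multiple of $u_1$. Hence $(\hat u_1)_{\sigma'}-(\hat u_1)_\sigma\ge-o(1)$. By symmetry,
\begin{equation}\label{eq:idempotent}
(\hat u_1)_\sigma=o(1)\qquad(\sigma\ne\sigma_1).
\end{equation}

\emph{Step 3: $\widetilde U$ is a field.} Partition $\Sigma$ into $\{\sigma_1\}$, the blocks of Step~2, and the additional block $\Sigma'_{\tau_1}$ if $e=1$. There are $(e+1)f=f+j$ blocks. Let $A\subset\bR^\Sigma$ be the algebra of functions that are constant on blocks.

Each $\hat u_i$ is within $O(1)$ of an element $a_i\in A$. Modulo $F_\bR$, the vectors $a_i/X$ converge to the independent vectors $\pi(u_i)$. Hence an element of $A$ of norm $O(X^2)$ is, modulo $F_\bR$, a combination of the $a_i$ with coefficients $O(X)$. It therefore lies within $O(X)$ of $\widetilde U_\bR$. Since $\hat u_i\hat u_{i'}=a_ia_{i'}+O(X)$, all products $\hat u_i\hat u_{i'}$ lie within $O(X)$ of $\widetilde U_\bR$.

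Because $F\widetilde U\subset\widetilde U$, multiplication in $K$ induces a bilinear map
\[
\mu_n\colon U\times U\longrightarrow K/\widetilde U=\bL_\bQ/U.
\]
It is integral for the fixed lattices coming from $\bL$. The quotient norm on $K_\bR/\widetilde U_\bR$ is comparable to $X$ times a fixed norm on $\bL_\bR/U_\bR$. So $\mu_n$ is bounded, and we may assume that $\mu_n=\mu$ is constant.

By \eqref{eq:idempotent}, we have $\hat u_1\hat u_i=(\hat u_i)_{\sigma_1}\hat u_1+o(X)$ for all $i$. Thus $\mu(u_1,\cdot)=0$. As $\mu$ is rational, it also vanishes on the conjugates of $u_1$, so $\mu=0$. Therefore $\widetilde U$ is a subfield of $K$ that strictly contains $F$.

It follows that $\widetilde U=K$ and $[K:F]=e+1$. By \eqref{eq:cases}, we must have $F=\bQ$, $d=3$ and $j=e=2$.
\end{proof}

\subsection{Cubic fields}

\begin{prop}\label{prop:cubic}
In every minimal sequence, $[K:F]=2$.
\end{prop}

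\begin{proof}
Otherwise we are in the situation of Proposition~\ref{prop:dichotomy}. Fix a section $S$ and a place $\sigma_1\notin S$, and apply Proposition~\ref{prop:axis} to $\Lambda_S$. The field of definition of the $\sigma_1$-axis has degree at most $3$. It contains the field of definition of the image of the axis in $\bL_\bR$, which is quadratic. So the axis is an irrational line in a rational plane $U\subset\Lambda_S\otimes\bQ$.

Let $\delta\colon\Lambda_S\to\bZ$ be a nonzero linear form vanishing on $U$. In $K$ we can write $\delta(z)=\Tr(\beta z)=\sum_\sigma\beta_\sigma z_\sigma$ with $\beta\in K^\times$. Consider the norm
\[
|z|_\delta=\sum_\sigma|\beta_\sigma z_\sigma|,
\]
which depends on $n$, and let $\lambda_1\le\lambda_2$ be the successive minima of $U\cap\Lambda_S$ for it.

If $\delta=\sum\delta_\sigma\ell_\sigma$, then $|\cdot|_\delta$ converges to the seminorm $\sum|\delta_\sigma\ell_\sigma|$. We have $\delta_{\sigma_1}=0$, so this seminorm vanishes on the axis. There are pairs of independent vectors of $U\cap\Lambda_S$ arbitrarily close to an irrational line. Hence $\lambda_2\to0$.

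Choose $s\in\Sigma$ such that the other two conjugates of $\beta$ have the same sign. Then every totally positive $\alpha\in U\cap\Lambda_S$ satisfies
\begin{equation}\label{eq:half}
|\beta_s\alpha_s|=\tfrac12|\alpha|_\delta\ge\tfrac12\lambda_1.
\end{equation}
Let $C$ be the constant of Proposition~\ref{prop:domination}, fix $0<\varepsilon<1/(2C)$, and put $R=3\lambda_2/\varepsilon$. The region
\[
\{z\in U_\bR\mid|z|_\delta\le R,\ |\beta_sz_s|\le\varepsilon\lambda_1\}
\]
contains at least the fraction $\varepsilon\lambda_1/R$ of the area of the ball of radius $R$. By Minkowski's second theorem, its area is at least $2\varepsilon R/\lambda_2=6$ times the covolume of $U\cap\Lambda_S$. So it contains a nonzero lattice point $y$.

Proposition~\ref{prop:domination} gives a totally positive $\alpha\in\cO_K$ with $\alpha_\sigma\le C|y_\sigma|$ for all $\sigma$. For large $n$ we have $|\delta(\alpha)|\le CR<1$, so $\alpha\in U$. But $|\beta_s\alpha_s|\le C\varepsilon\lambda_1<\lambda_1/2$, contradicting \eqref{eq:half}.
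\end{proof}

\subsection{Relative quadratic extensions}\label{subsec:relative}

From now on $[K:F]=2$. Fix a section $S$.

\begin{lemma}\label{lem:algebraic}
Let $x=x_n\in\cO_K$ be such that $\cO_F+\cO_Fx$ has bounded index in $\cO_K$. Suppose that $|x_\sigma|\to\infty$ for $\sigma\notin S$, and that $x_\sigma\to\xi_\sigma\in\bR$ for $\sigma\in S$. Then every $\xi_\sigma$ is algebraic.
\end{lemma}

\begin{proof}
Under $(a,b)\mapsto a+bx$, we may assume that $\cO_K$ corresponds to a fixed lattice in $F^2$. Take $T_\sigma=1$ on $S$ and $T_\sigma=|x_\sigma|$ elsewhere. Along a subsequence, the two limit forms above $\tau$ are
\[
\tau(a)+\xi_{S(\tau)}\tau(b)\qquad\text{and}\qquad\pm\tau(b).
\]
Lemma~\ref{lem:limit} and Proposition~\ref{prop:axis}(1) show that the axis of the second form is spanned by an algebraic vector. On this axis, $\xi_{S(\tau)}=-\tau(a)/\tau(b)$.
\end{proof}

\begin{prop}\label{prop:small}
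In every minimal sequence, $f\le2$.
\end{prop}

\begin{proof}
Suppose that $f\ge3$. Fix $\sigma_1\notin S$, lying above $\tau_1$, and apply Proposition~\ref{prop:axis} to $\Lambda_S$. As before, the resulting space $U$ is an $F$-subspace.

It is a proper subspace. Indeed, otherwise take $\sigma\notin S\cup\{\sigma_1\}$. By part (3) of that proposition, $\ell_\sigma$ is a nonzero multiple of one coordinate in the basis $(u_i)$. The coordinates of a rational vector in this basis are Galois conjugate, so $\ell_\sigma$ vanishes on no nonzero rational vector. This contradicts $\ell_\sigma(1)=0$.

Thus $U$ is an $F$-line whose $\tau_1$-component is the $\sigma_1$-axis. In particular $U\ne F$, and $\ell_{S(\tau_1)}$ vanishes on $U$. Fix a nonzero $x\in U\cap\Lambda_S$. Then $\cO_F+\cO_Fx$ has bounded index in $\cO_K$, and
\[
x_{S(\tau_1)}\to0,\qquad x_\sigma=O(1)\quad(\sigma\in S),\qquad|x_\sigma|\asymp X\quad(\sigma\notin S).
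\]
We now multiply $x$ by units of $F$ three times. This does not change the index.

First, choose a unit that has absolute value greater than $1$ at $\tau_1$ and less than $1$ at every other place. Multiplying by powers of it whose exponents tend to infinity sufficiently slowly, we arrange that
\[
\eta:=\max_{\sigma\in S}|x_\sigma|\to0,\qquad|x_\sigma|=X^{1+o(1)}\quad(\sigma\notin S).
\]
Since $|N_{K/\bQ}(x)|\ge1$, we have $\eta\ge X^{-1-o(1)}$. We may assume that the maximum is attained at $S(\tau_*)$ for a fixed place $\tau_*$.

Second, Dirichlet's unit theorem gives units of absolute value $\asymp\eta^{-1}$ at $\tau_*$ and $\asymp\eta^{1/(f-1)}$ at the other places. After multiplying by them, we may assume that $x_{S(\tau_*)}\to\xi\ne0$ and that $x_\sigma\to0$ at the other places of $S$. For $\sigma\notin S$ we still have
\[
|x_\sigma|\ge X^{1-\frac1{f-1}-o(1)}\to\infty.
\]

Finally, the group $\log|\tau_*(\cO_F^\times)|$ has rank $f-1\ge2$, so it is dense in $\bR$. Choose $t>0$ with $t\xi$ transcendental, and units whose values at $\tau_*$ converge to $t$. Multiplying by these units, and running through them sufficiently slowly, we preserve all the other limits and obtain $x_{S(\tau_*)}\to t\xi$. This contradicts Lemma~\ref{lem:algebraic}.
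\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Among the sequences of subfields of members of $\mathcal K$ that have constant degree and discriminant tending to infinity, choose one, $(K_n)$, of least degree. Such sequences exist by Hermite's theorem. By Lemma~\ref{lem:descent}, all $K_n$ have property $\mathrm U(\rho,m')$ for fixed $\rho$ and $m'$.

By minimality, the proper subfields of the $K_n$ have bounded discriminant. Their compositum in $K_n$ therefore has bounded discriminant. It is a proper subfield for large $n$, and along a subsequence it is a fixed field $F$. Hence $(K_n)$ is a minimal sequence. Propositions~\ref{prop:cubic} and~\ref{prop:small} give $[K_n:F]=2$ and $[F:\bQ]\le2$. If $F=\bQ$, then (1) holds. Otherwise (2) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both cases of Theorem~\ref{thm:structure}, some member of $\mathcal K$ has a quadratic subfield.
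\end{proof}

\section{Application to indecomposables}\label{sec:app}

\subsection{Finiteness of fields with few indecomposables}

We use the following result of Kala and Yatsyna \cite{KY21}: for each $d$ there is an integer $P(d)$ such that, in the ring of integers of any number field of degree $d$, every sum of squares is a sum of at most $P(d)$ squares. The passage from indecomposables to universal forms below is standard; see \cite{KT23}.

\begin{cor}\label{cor:indec}
For all $d$ and $N$, only finitely many totally real fields $K$ of degree $d$ without a quadratic subfield satisfy $\iota(K)\le N$.
\end{cor}

\begin{proof}
The squares of units have index at most $2^{d-1}$ in the group of totally positive units. So the indecomposables fall into $N'\le2^{d-1}N$ classes modulo squares of units. Let $\alpha_1,\dots,\alpha_{N'}$ be representatives.

By induction on the trace, every element of $\cO_K^+$ is a sum of indecomposables. It is therefore of the form $\sum\alpha_is_i$, where each $s_i$ is a sum of squares. Hence the diagonal form
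\[
\sum_{i=1}^{N'}\alpha_i\bigl(x_{i,1}^2+\dots+x_{i,P(d)}^2\bigr)
\]
is universal. Its rank is at most $2^{d-1}NP(d)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
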